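# Spectral minimal partitions of the square and of the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures on spectral minimal partitions. First, the minimal 3-partitions of the square are exactly the nodal partitions of the third eigenfunctions of the Aharonov–Bohm operator with pole at the centre. The same holds for every regular polygon. Second, the tetrahedral partition is the unique minimal 4-partition of the sphere, in every dimension. Both results rest on one topological balancing lemma. No assumption is made on the topology or symmetry of the competitors.

## 1. Introduction

A *$k$-partition* of a domain or manifold $\Omega$ is a family of $k$ disjoint, nonempty, connected open subsets $D_l$. It is *minimal* if it attains
$$\mathfrak L_k(\Omega)=\inf\ \max_l\lambda_1(D_l),$$
where $\lambda_1$ is the first Dirichlet eigenvalue. We identify partitions whose cells have the same ground states.

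Minimal partitions exist and are regular [CTV, HHT1]. In the plane they are nodal partitions of Aharonov–Bohm operators with half-integer fluxes [HH1], but the number and position of the poles are unknown. This motivated the study of the Dirichlet eigenvalues $\lambda_j^a$ of
$$H_a=(i\nabla+A_a)^2,\qquad A_a(x)=\frac{(x-a)^\perp}{2|x-a|^2},$$
as functions of the pole $a$ [BH1, BNNT]. Abatangelo and Felli [AF] determined their local behaviour. Here we address the underlying global problem of identifying the minimal partitions.

### Previous results

A bipartite partition is minimal exactly when it is the nodal partition of a Courant-sharp eigenfunction [HHT1]. Few non-bipartite minimizers are known. Apart from essentially one-dimensional cases such as thin tori [HH2], they are 3-partitions in rotationally symmetric settings:

- the Y-partition of $\mathbb S^2$, by Helffer, Hoffmann-Ostenhof and Terracini [HHT2];
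- its extension to higher-dimensional spheres, by Soave and Terracini [ST] and Ognibene and Velichkov [OV];
- the Y-partition for the disc and the planar harmonic oscillator, by Sundqvist [Su].

Berkolaiko, Canzani, Cox and Marzuola [BCCM] proved minimality of further partitions within restricted topological classes.

For the square, computations [BHV, BHH, BH1] led to the conjecture that $\mathfrak L_3=\lambda_3^0$, with a continuous family of minimizers. The 3-partition problem for the equilateral triangle was also open; see [BH2] for a survey.

For the sphere, the tetrahedron was proposed as the minimal 4-partition in [HHT2, §7.5]. Related computations appear in [ER, Bo]. Regularity near tetrahedral junctions is studied in the recent preprint [T].

### New results

The map $w\mapsto e^{i\theta/2}w$ identifies $H_0$ with $-\Delta$ on functions satisfying $w(r,\theta+2\pi)=-w(r,\theta)$. We call an eigenfunction *real* if $w$ is real.

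**Theorem A.** *Let $P$ be a regular $N$-gon centred at $0$, $N\ge3$. Then $\mathfrak L_3(P)=\lambda_3^0$. The minimal 3-partitions are exactly the nodal partitions of the real eigenfunctions for $\lambda_3^0$.*

1. *If $N\ge4$, then $\lambda_3^0$ has multiplicity two. The minimal partitions form a circle, and in each of them the three cells meet at $0$. Moreover $\lambda_3^a<\lambda_3^0$ for all $a\in P\setminus\{0\}$.*
2. *If $N=3$, the minimal partition is unique. It is cut out by the segments from $0$ to the midpoints of the sides.*

Let $T_1,\dots,T_4\subset\mathbb S^2$ be the radial projections of the open faces of a regular tetrahedron. Define $\alpha>0$ by
$$\lambda_T:=\lambda_1(T_1)=\alpha(\alpha+1).$$
Numerically $\alpha\approx1.826$. For $d\ge3$, the *tetrahedral partition* of $\mathbb R^d$ consists of the sets $\operatorname{cone}(T_j)\times\mathbb R^{d-3}$. We use the same name for its trace on a sphere or ball centred at $0$.

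**Theorem B.** *For every $d\ge3$,*
$$\mathfrak L_4(\mathbb S^{d-1})=\alpha(\alpha+d-2),$$
*and the tetrahedral partition is the unique minimizer up to rotation. It is also the unique minimizer, up to rotation, for the unit ball of $\mathbb R^3$. For the standard Gaussian measure $\gamma_d$ with energy $\int|\nabla u|^2d\gamma_d$, one has $\mathfrak L_4(\mathbb R^d,\gamma_d)=\alpha$.*

Restricting a homogeneous function to the sphere gives the following consequence.

**Corollary C.** *Let $u\in H^1_{\rm loc}(\mathbb R^d)$, $d\ge3$, be continuous, homogeneous of degree $\beta>0$, and harmonic in $\{u\neq0\}$. If this set has at least four components, then $\beta\ge\alpha$. If $\beta=\alpha$, the components form a tetrahedral partition.*

This applies to blow-ups of optimal partitions and of harmonic maps into trees. It is the four-phase counterpart of the sharp frequency bound $3/2$ for three phases.

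Our results concern the maximum of the eigenvalues. We do not settle Bishop's conjecture on their sum [HHT2] or the hexagonal conjecture.

### Method

We cut the domain into pieces on which the relevant quadratic form has only one negative direction. A degree argument modulo 3 chooses a rotation, and amplitudes for the ground states, that neutralize all these directions at once. This argument is in the tradition of Dold's theorem [Do]. For the sphere, the pieces are the faces of a cube. A polygon has no continuous symmetry, so we first reduce its problem, without loss, to one on a circle.

## 2. The balancing lemma

Call $u_1,\dots,u_k\in H^1$ *segregated* if they are nonnegative, nonzero, and $u_ju_l=0$ for $j\ne l$. Ground states of the cells of a partition are segregated. We call the index $l$ a *label*. For $c_l\in\mathbb C$, almost everywhere,
$$\Big|\sum c_lu_l\Big|^2=\sum|c_l|^2u_l^2,\qquad \Big|\nabla\sum c_lu_l\Big|^2=\sum|c_l|^2|\nabla u_l|^2. \tag{1}$$

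Let $\Theta=\{t\in[0,\infty)^k:\sum t_l=1\}$. Let $\Sigma\subset[0,\infty)^k$ be the set of vectors with at most one nonzero entry. The *majority map* $M:[0,\infty)^k\to\Sigma$ is
$$M(a)_l=\Big(a_l-\sum_{j\ne l}a_j\Big)_+.$$
These combinations also underlie [CTV]. We use two elementary facts.

**(F1)** If $M(a)=0$, there are unit complex numbers $\omega_l$ with $\sum\omega_la_l=0$. Indeed, the $a_l$ are the side lengths of a closed, possibly degenerate, polygon.

**(F2)** Suppose $t\in\Theta$ and $u=\sum t_lu_l$ is continuous and positive on a connected open set. Then on that set $u=t_lu_l$ for one label $l$, and all other $u_j$ vanish. Indeed, each $t_lu_l/u$ is in $H^1_{\rm loc}$ and takes values in $\{0,1\}$.

**Lemma 1.** *Let $\zeta=e^{2\pi i/3}$ and let $S$ be the unit sphere of $\mathbb C^r$. Let $y_1,\dots,y_m:S\times\Theta\to\Sigma$ be continuous, with $y_j(z,t)_l=0$ whenever $t_l=0$. Suppose*
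$$m<k,\qquad 0\le 3m-k\le2r-2.$$
*Then there is $(z,t)$ such that $y_j(\zeta^sz,t)=0$ for all $j$ and all $s\in\{0,1,2\}$.*

We need the cases $(r,m,k)=(1,1,3)$ and $(2,2,4)$.

*Proof.* Suppose not. Divide the array $(y_j(\zeta^sz,t))_{j,s}$ by the sum of all its entries. This gives a continuous map $y(z,t)$ into
$$Y=\Big\{y=(y_{j,s})\in\Sigma^{3m}:\ \bar y:=\sum_{j,s}y_{j,s}\in\Theta\Big\}.$$
Let $b$ be the barycentre of $\Theta$, and let $X=\{y\in Y:\bar y=b\}$. Fixing the label used in each of the $3m$ slots shows that $X$ is a finite union of polytopes of dimension $3m-k$.

Put $\hat y=\big(\sum_s\zeta^{-s}y_{j,s}\big)_j\in\mathbb C^{mk}$. Then
$$\hat y(\zeta z,t)=\zeta\hat y(z,t),\qquad \bar y(\zeta z,t)=\bar y(z,t).$$
If $\hat y=0$, then $y_{j,0}=y_{j,1}=y_{j,2}$ for every $j$, so at most $m<k$ labels occur. Hence $\hat y\ne0$ on $X$.

Let $\mathcal A$ be the space of complex linear maps $\mathbb C^{mk}\to\mathbb C^r$. The semialgebraic set
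$$\{(y,\tau,A)\in X\times[0,\infty)\times\mathcal A:\ A\hat y=\tau e_1\}$$
has dimension at most $(3m-k)+1+\dim_{\mathbb R}\mathcal A-2r<\dim_{\mathbb R}\mathcal A$. We can therefore fix $A$ with $A\hat y\notin[0,\infty)e_1$ for all $y\in X$.

Let $B$ be the closed unit ball of $\mathbb C^r$. For $0\le\rho\le1$ and $z\in S$, put $\chi=(2\rho-1)_+$ and
$$F(\rho z,t)=(1-\chi)\,(\rho z,\ t-b)+\chi\,\big(A\hat y(z,t),\ \bar y(z,t)-b\big).$$
This maps $B\times\Theta$ continuously into $\mathbb C^r\times\{x\in\mathbb R^k:\sum x_l=0\}$, a space of the same dimension.

If $t_l=0$, the second component of $F$ has $l$-th entry $-1/k$. If $\rho=1$ and the second component vanishes, then $y(z,t)\in X$. So the image of $\partial(B\times\Theta)$ misses the ray $[0,\infty)(e_1,0)$. The Brouwer degree of $F$ at $0$ is therefore zero.

On the other hand, $F$ commutes with multiplication by $\zeta$ in the first factor. Its only zero with $\rho\le1/2$ is $(0,b)$, of index $1$. The other zeros form a compact subset of the interior region where the $\mathbb Z_3$-action is free. There $F$ is a section of a vector bundle over the quotient manifold, so a small equivariant perturbation makes these zeros nondegenerate. They then occur in triples of equal index. The degree is thus $1$ modulo $3$, a contradiction. ∎

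## 3. Regular polygons

Normalize $P$ to have inradius $1$, with a side on the line $x=1$. Put
$$\beta=\pi/N,\qquad L=3\beta/2\le\pi/2,\qquad c=\cos L\ge0.$$
The *spokes* $S_n=P\cap\{\theta=n\beta\}$ cut $P$ into $2N$ congruent triangles. Let $E_n$ be the triangle between $S_n$ and $S_{n+1}$. In particular
$$E=E_0=\{0<y<x\tan\beta,\ x<1\}.$$
Let $V$ be the space of real functions in $H^1(E)$ vanishing on $x=1$. Let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of the Dirichlet integral on $V$. They are the Dirichlet eigenvalues of $P$ on functions invariant under all its symmetries.

Call $\Psi\in V\otimes\mathbb C$ *admissible* if it is real on $S_0$ and takes values in $e^{iL}\mathbb R$ on $S_1$. Let $\Lambda$ be the minimum Rayleigh quotient of an admissible function. Put
$$Q_D(w)=\int_D\big(|\nabla w|^2-\Lambda|w|^2\big),$$
and write $Q_D(\cdot,\cdot)$ for the bilinear form. We will show that $\Lambda=\lambda_3^0=\mathfrak L_3(P)$.

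### 3.1. One triangle

**Lemma 2.** $\Lambda<\mu_2$.

*Proof.* Use the admissible function $x(1-x)e^{3i\theta/2}$. Its energy is $\frac16\tan\beta+\frac94\cdot\frac{\beta}{12}$ and its squared norm is $\frac1{60}\tan\beta$. Hence
$$\Lambda\le10+\tfrac{45}4\,\beta\cot\beta .$$

For $N=3$, Lamé's eigenvalues of $P$ are $\frac{4\pi^2}{27}\{3,7,7,12,\dots\}$. The second eigenspace contains no nonzero invariant function, so $\mu_2\ge16\pi^2/9$. For $N=4$, separation of variables gives $\mu_2=5\pi^2/2$.

For $N\ge5$, extend functions by zero to the sector of angle $\beta$ and radius $1/\cos\beta$. Writing $j_{\nu,p}$ for the Bessel zeros, we get
$$\mu_2\ge\min(j_{0,2}^2,j_{N,1}^2)\cos^2\beta>30.4\cos^2\beta .$$
These estimates give the following bounds.

| $N$ | $3$ | $4$ | $5$ | $\ge6$ |
|---|---|---|---|---|
| $\Lambda<$ | $16.9$ | $18.9$ | $19.75$ | $21.25$ |
| $\mu_2>$ | $17.5$ | $24.6$ | $19.85$ | $22.8$ |

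In every case $\Lambda<\mu_2$. ∎

By the min-max principle, Lemma 2 implies that for $\chi,z\in V$,
$$Q_E(\chi)<0,\quad Q_E(\chi,z)=0,\quad z\ne0\quad\Longrightarrow\quad Q_E(z)>0. \tag{2}$$

Define $B(a,b)=c(|a|^2+|b|^2)-2\operatorname{Re}(a\bar b)$.

**Lemma 3.** *There are continuous linear functionals $\ell_0,\ell_1$ on $V$ and functions $\phi_0,\phi_1\in V$ with the following properties.*

*(a) $\ell_s(w)$ depends only on the trace of $w$ on $S_s$, and is nonnegative when $w\ge0$.*

*(b) $\phi_0=0$ on $S_1$ and $\phi_1=0$ on $S_0$. Each $\phi_s$ is positive in $E$ and has $\ell_s(\phi_s)=1$, except that $\phi_0\equiv0$ when $N=3$.*

*(c) For $w\in V\otimes\mathbb C$, put $z=w-\ell_0(w)\phi_0-\ell_1(w)\phi_1$. Then*
$$Q_E(w)=B\big(\ell_0(w),\ell_1(w)\big)+Q_E(z), \tag{3}$$
*and $Q_E(z)>0$ unless $z=0$.*

*Proof.* Write $Q=Q_E$. It suffices to treat real $w$.

**Case $N\ge4$.** Here $0<c<1$. The admissible functions are exactly $\Psi=\phi_0+e^{iL}\phi_1$ with $\phi_s\in V$, $\phi_0|_{S_1}=0$ and $\phi_1|_{S_0}=0$. A minimizer satisfies
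$$Q(\phi_0+c\phi_1,v)=0\ \text{ if }v|_{S_1}=0,\qquad Q(\phi_1+c\phi_0,v)=0\ \text{ if }v|_{S_0}=0. \tag{4}$$
In particular $-\Delta\phi_s=\Lambda\phi_s$ in $E$.

Neither component of a minimizer vanishes identically. For example, if $\phi_1\equiv0$, the second equation gives $\phi_0$ zero Cauchy data on $S_1$, so $\phi_0\equiv0$ as well.

Let $\tau(\theta)=\min\{L,\operatorname{dist}(\theta,\pi\mathbb Z)\}$. The map $re^{i\theta}\mapsto re^{i\tau(\theta)}$ is 1-Lipschitz, and composing with it preserves modulus and admissibility. So we may choose a minimizer with $\phi_0,\phi_1\ge0$. Both are then positive in $E$ by the strong maximum principle.

Put $\kappa=-Q(\phi_0,\phi_1)$. By (4), $Q(\phi_0)=Q(\phi_1)=c\kappa$. The function $\phi_0$ alone is admissible and is not a minimizer, so $\kappa>0$. Normalize $\kappa=1$ and define
$$\ell_1(v)=-\frac{Q(\phi_0+c\phi_1,v)}{1-c^2},\qquad \ell_0(v)=-\frac{Q(\phi_1+c\phi_0,v)}{1-c^2}.$$
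By (4), $\ell_s$ depends only on the trace on $S_s$, and $\ell_s(\phi_{s'})=\delta_{ss'}$.

To prove positivity, let $v\ge0$. Points have zero capacity, so by approximation we may assume that $v$ vanishes near the corners of $E$. A cutoff that preserves the trace on $S_1$ then lets us assume that $v$ is supported near a compact part of the open segment $S_1$. The second equation in (4) gives
$$\ell_1(v)=-Q(\phi_0,v)=-\int_{S_1}v\,\partial_\nu\phi_0\ge0.$$
The argument for $\ell_0$ is the same.

Finally, $\ell_0(z)=\ell_1(z)=0$, so $z$ is $Q$-orthogonal to $\phi_0$ and $\phi_1$. This gives (3). The last assertion follows from (2) with $\chi=\phi_0+\phi_1$, since $Q(\chi)=2c-2<0$.

**Case $N=3$.** Here $c=0$. Thus $\Lambda=\min(\Lambda_0,\Lambda_1)$, where $\Lambda_s$ is the lowest eigenvalue on $V$ with an additional Dirichlet condition on $S_s$.

By reflection, $\Lambda_0$ is the first Dirichlet eigenvalue of the kite formed by $E_0$ and $E_1$. This kite contains a sector of angle $\pi/3$ and radius $\sqrt3$. Hence $\Lambda_0\le j_{3,1}^2/3<13.6$.

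Similarly, $\Lambda_1$ is the first Dirichlet eigenvalue of the triangle $\{|y|/\sqrt3<x<1\}$. Apply the one-dimensional Poincaré inequality in $x$, together with $(1-s)^{-2}\ge1+\frac{27}4s^2$ for $0\le s<1$. This bounds $\Lambda_1$ below by the ground energy of $-\partial_y^2+\pi^2+\frac94\pi^2y^2$. That energy is $\pi^2+\frac32\pi>14.5$. So $\Lambda=\Lambda_0<\Lambda_1$.

Let $\phi_1$ be the positive ground state of the kite, restricted to $E$. Set $\phi_0=0$ and $\ell_0(v)=-Q(\phi_1,v)$. As above, $\ell_0$ satisfies (a).

Consider the form $\int_E|\nabla v|^2+\sigma\int_{S_1}v^2$ on $V$. As $\sigma$ goes from $0$ to $\infty$, its lowest eigenvalue increases continuously from $\mu_1<\Lambda$ to $\Lambda_1>\Lambda$. Choose $\sigma>0$ for which it equals $\Lambda$, and let $\chi\ge0$ be the ground state. Then
$$Q(\chi,v)=-\sigma\int_{S_1}\chi v\qquad(v\in V).$$
The trace of $\chi$ on $S_1$ is nonzero because $\Lambda<\Lambda_1$, so $Q(\chi)<0$. Put $\ell_1(v)=\int_{S_1}\chi v\big/\int_{S_1}\chi\phi_1$.

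Since $Q(\phi_1)=0$, expanding $Q(z+\ell_1(w)\phi_1)$ gives (3). Since $\ell_1(z)=0$, we have $Q(\chi,z)=0$, and (2) applies. ∎

Now transport these objects by the symmetries of $P$. Each spoke $S_n$ receives a functional $\ell_n$, which is the same from both sides. It also receives a function $\phi_n\in H_0^1(P)$, even across $S_n$ and supported in $\overline{E_{n-1}\cup E_n}$. Lemma 3 holds on $E_n$ with $\ell_n,\ell_{n+1},\phi_n,\phi_{n+1}$.

### 3.2. The Aharonov–Bohm eigenfunctions

Let $\mathcal H$ be the space of real antiperiodic $H^1$ functions on the double cover of $P\setminus\{0\}$ that vanish over $\partial P$. On the cover, spokes are indexed modulo $4N$. For $w\in\mathcal H$, put $a_n=\ell_n(w)$, so that $a_{n+2N}=-a_n$. Summing (3) gives
$$Q_P(w)=\sum_{n=0}^{2N-1}B(a_n,a_{n+1})+\sum_{n=0}^{2N-1}Q_{E_n}(z_n). \tag{5}$$
On antiperiodic sequences, the first sum is a quadratic form with eigenvalues
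$$2\Big(\cos\frac{3\pi}{2N}-\cos\frac{j\pi}{2N}\Big),\qquad j=\pm1,\pm3,\dots,\pm(2N-1).$$
Exactly two are negative. The kernel consists of the multiples of the sequences $\sin(nL-\varphi)$.

Let $W\subset\mathcal H$ be the subspace where $(a_n)$ is orthogonal to the two negative directions. Then $Q_P\ge0$ on $W$, so $\lambda_3^0\ge\Lambda$. The null vectors of $Q_P$ in $W$ are exactly the multiples of
$$U^\varphi=\sum_n\sin(nL-\varphi)\,\phi_n,$$
where $\varphi\in\mathbb R$ if $N\ge4$, and $\varphi=0$ if $N=3$. Polarizing (5) shows that each $U^\varphi$ is an eigenfunction with eigenvalue $\Lambda$. The description of the null vectors also gives $\lambda_5^0>\Lambda$ for $N\ge4$, and $\lambda_4^0>\Lambda$ for $N=3$.

For $N\ge4$, consider the complex eigenfunction $\Psi=\sum_ne^{inL}\phi_n$. Between $S_{n-1}$ and $S_{n+1}$, the solution $\operatorname{Re}(e^{-inL}\Psi)$ is nonnegative and nontrivial, hence positive. Thus $\Psi=|\Psi|e^{i\vartheta}$ has no zeros in the punctured polygon. Its phase defines a continuous map
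$$\vartheta:P\setminus\{0\}\to\mathbb R/3\pi\mathbb Z,$$
with $\vartheta=nL$ on $S_n$ and $nL<\vartheta<(n+1)L$ on $E_n$. We have $U^\varphi=|\Psi|\sin(\vartheta-\varphi)$. Put
$$\Omega_j=\{\varphi+j\pi<\vartheta<\varphi+(j+1)\pi\},\qquad j=0,1,2.$$
For $N=3$, let $\Omega_j$ be the kite between $S_{2j}$ and $S_{2j+2}$.

In both cases, each $\Omega_j$ contains a spoke and is a union of nodal domains of $U^\varphi$. The three functions $U^\varphi1_{\Omega_j}\in\mathcal H$ have Rayleigh quotient $\Lambda$, so $\lambda_3^0=\Lambda$.

Courant's theorem holds in $\mathcal H$ with its usual proof. It shows that each $\Omega_j$ is connected and that $\lambda_2^0<\Lambda$. Hence the multiples of the $U^\varphi$ are all the real eigenfunctions for $\lambda_3^0$. The function $U_j=|U^\varphi|1_{\Omega_j}$ is the ground state of $\Omega_j$, and $\mathfrak L_3(P)\le\Lambda$.

### 3.3. The lower bound

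Let $u_1,u_2,u_3\in H^1_0(P)$ be segregated. For $t\in\Theta$, put $v_l=t_lu_l$ and
$$p_n=M\big(\ell_n(v_1),\ell_n(v_2),\ell_n(v_3)\big)\in\Sigma .$$
Let $\varepsilon_n=1$ if $p_n$ and $p_{n+1}$ are nonzero and have the same label. Otherwise let $\varepsilon_n=-1$.

**Lemma 4.** *For every $n$,*
$$\sum_lQ_{E_n}(v_l)\ge B\big(|p_n|,\varepsilon_n|p_{n+1}|\big).$$
*If equality holds, then*
$$\sum_lv_l=\big|\,|p_n|\phi_n+\varepsilon_n|p_{n+1}|\phi_{n+1}\big|\quad\text{on }E_n. \tag{6}$$
*If equality holds and $N=3$, then whichever of $p_n,p_{n+1}$ has even index is zero.*

*Proof.* By (1), the left side equals $Q_{E_n}(w)$ for any $w=\sum\omega_lv_l$ with $|\omega_l|=1$.

Suppose first that $p_n$ and $p_{n+1}$ are not both zero. The two spokes play the same role, so we may assume that $p_n\ne0$, with label $1$. Take $w=v_1-v_2-v_3$. Then $\ell_n(w)=|p_n|$.

If $\varepsilon_n=1$, then $\ell_{n+1}(w)=|p_{n+1}|$. If $\varepsilon_n=-1$, then $\ell_{n+1}(w)\le-|p_{n+1}|$. Since $c\ge0$, the function $b\mapsto B(|p_n|,b)$ is strictly decreasing for $b\le0$. Lemma 3 now gives the inequality.

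Equality forces $\ell_{n+1}(w)=\varepsilon_n|p_{n+1}|$ and $z=0$, which gives (6). For $N=3$, the condition $z=0$ also makes $w$ vanish on the even spoke, which gives the last assertion.

Suppose now that $p_n=p_{n+1}=0$. By (F1), choose the $\omega_l$ so that the functional of the odd spoke annihilates $w$. Lemma 3 gives $Q_{E_n}(w)\ge0$. Equality forces $w=0$ on $E_n$, because either $c>0$ or the even-indexed $\phi$ is zero. ∎

Since $2NL=3\pi$, we can join the points $p_n$ into a loop $\Gamma_t:\mathbb R/3\pi\mathbb Z\to\Sigma$:
$$\Gamma_t(nL+s)=M\Big(\frac{\sin(L-s)}{\sin L}\,p_n+\frac{\sin s}{\sin L}\,p_{n+1}\Big),\qquad0\le s\le L.$$
It depends continuously on $t$, and it avoids the label $l$ when $t_l=0$.

On the $n$-th interval, $|\Gamma_t|=|g_n|$, where $g_n''+g_n=0$ and $g_n$ has endpoint values $|p_n|$ and $\varepsilon_n|p_{n+1}|$. Integration by parts gives
$$\sin L\int_0^L\big((g_n')^2-g_n^2\big)=B\big(|p_n|,\varepsilon_n|p_{n+1}|\big).$$
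Summing Lemma 4 over $n$, we obtain
$$\sum_lt_l^2\,Q_P(u_l)\ \ge\ \sin L\int_0^{3\pi}\big((|\Gamma_t|')^2-|\Gamma_t|^2\big). \tag{7}$$

Apply Lemma 1 with $(r,m,k)=(1,1,3)$ and $y_1(e^{2i\varphi/3},t)=\Gamma_t(\varphi)$. It yields a *balanced pair* $(\varphi,t)$, meaning that
$$\Gamma_t(\varphi)=\Gamma_t(\varphi+\pi)=\Gamma_t(\varphi+2\pi)=0.$$
Wirtinger's inequality on the three intervals of length $\pi$ shows that the right side of (7) is nonnegative. So the $Q_P(u_l)$ cannot all be negative. This proves $\mathfrak L_3(P)=\Lambda=\lambda_3^0$.

### 3.4. All minimizers

Assume $Q_P(u_l)\le0$ for every $l$. Choose a balanced pair for which $t$ has as many positive entries as possible. Equality holds in Lemma 4 and in Wirtinger's inequality. We claim that
$$\sum_lt_lu_l=\sum_jA_jU_j \tag{8}$$
for constants $A_j\ge0$, not all zero.

For $N=3$, all even-indexed $p_n$ vanish. We may therefore take $\varphi=0$, and (8) follows from (6).

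For $N\ge4$, equality in Wirtinger's inequality gives $|\Gamma_t(\vartheta)|=A_j|\sin(\vartheta-\varphi)|$ on the $j$-th interval of length $\pi$. On $E_n$, with $s=\vartheta-nL$, we have
$$\phi_n=|\Psi|\frac{\sin(L-s)}{\sin L},\qquad\phi_{n+1}=|\Psi|\frac{\sin s}{\sin L}.$$
So (6) reads $\sum t_lu_l=|\Psi|\,|\Gamma_t(\vartheta)|$, which is (8).

By (F2), each $\Omega_j$ with $A_j>0$ carries a single label. If all $A_j$ are positive, the three nonzero functions $u_l$ must be multiples of the three $U_j$, as required.

Suppose that some $A_j$ vanishes. We first show that the $\Omega_j$ are separated by spokes. This is clear for $N=3$. For $N\ge4$, smoothness of $g_n$ gives $A_{j-1}=A_j$ whenever $\varphi+j\pi\notin L\mathbb Z$. So at least two of the points $\varphi+j\pi$ lie in $L\mathbb Z$, and hence all three do.

Next, exactly one $A_j$ vanishes. Otherwise, after relabelling, $t=(1,0,0)$ and $u_1=A_0U_0$, while $u_2$ and $u_3$ vanish on $\Omega_0$. All three traces then vanish on the two spokes bounding $\Omega_0$. Let $S_n$ be the spoke between $\Omega_1$ and $\Omega_2$. Choose $t'\in\Theta$ with
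$$t_1'=\tfrac12,\qquad t_2'\,\ell_n(u_2)=t_3'\,\ell_n(u_3).$$
Then $(\varphi,t')$ is balanced and has more positive entries, a contradiction.

Let $A_j$ be the vanishing coefficient. A function $u_l$ with $t_l=0$ lies in $H_0^1(\Omega_j)$ and has $Q_P(u_l)\le0$, so it is a multiple of $U_j$. A function $u_l$ with $t_l>0$ is a combination of the other two $U_i$, by (8) and (F2). Segregation again forces the three $u_l$ to be multiples of the three ground states.

### 3.5. Moving the pole

Let $N\ge4$ and $a\in P\setminus\{0\}$. Take $\varphi=\vartheta(a)$. Since $U^\varphi$ changes sign near each of its zeros, $a\in\partial\Omega_0\cap\partial\Omega_2$.

Given $j$, choose $i\in\{0,2\}\setminus\{j\}$. The set $\Omega_i\cup\{a\}\cup(\mathbb R^2\setminus P)$ is connected, because $\Omega_i$ contains a spoke, and it misses $\Omega_j$. So no loop in $\Omega_j$ winds around $a$, and $A_a$ can be gauged away in $\Omega_j$. The three gauged ground states give $\lambda_3^a\le\Lambda$.

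If equality held, a nonzero combination $f$ of them would be an eigenfunction of $H_a$. By unique continuation all three coefficients would be nonzero, so $|f|$ would be comparable to $|U^\varphi|$. But $f$ is analytic at $0$ and vanishes there to integer order, whereas $U^\varphi$ vanishes to half-odd-integer order by its Fourier–Bessel expansion. This contradiction completes the proof of Theorem A. ∎

## 4. The tetrahedral partition for $d=3$

Project the cube $[-1,1]^3$ radially onto $\mathbb S^2$, and let $K=\{x_3>\max(|x_1|,|x_2|)\}$ be one face. Alternate vertices of the cube form a regular tetrahedron whose edges are face diagonals. Each $T_j$ consists of three half-faces, which meet at its centre along its axes of symmetry.

The ground state of $T_j$ is therefore also the ground state of a half-face, with Dirichlet condition on the diagonal and Neumann conditions on the other two sides. Normalize it to equal $1$ at the centre of $T_j$. Odd reflection across the two diagonals of $K$ gives two Neumann eigenfunctions $\psi_1,\psi_2$ of $K$, with eigenvalue $\lambda_T$. They are continuous on $\overline K$, and their traces on the open edges are real-analytic.

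**Lemma 5.** *We have $\alpha<2$. The first positive Neumann eigenvalue of $K$ is $\lambda_T$, and its eigenspace is spanned by $\psi_1$ and $\psi_2$.*

*Proof.* The cap inscribed in $T_j$ has radius $\arccos(1/\sqrt3)$. It is a nodal domain of a spherical harmonic of degree two, so $\lambda_T<6$ and $\alpha<2$. This observation is recorded in [HHT2, §7.5].

Decompose eigenfunctions under the two commuting diagonal reflections. Among functions odd across a given diagonal, the lowest eigenvalue is $\lambda_T$, and it is simple.

A function even across both diagonals is a Neumann eigenfunction of the triangle $\{|x_2|<x_1<x_3\}$. This triangle is a chamber of the tetrahedral reflection group, so the function extends to an invariant spherical harmonic. There are none of degree one or two. Its eigenvalue is therefore $0$ or at least $12$. ∎

**Proposition 6.** *Let $u_1,\dots,u_4\in H^1(\mathbb S^2)$ be segregated, with Rayleigh quotients at most $\lambda_T$. Then, up to rotation and relabelling, $u_l$ is a ground state of $T_l$.*

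*Proof.* Let $g$ be a rotation of order three about a long diagonal of the cube. It permutes the six faces in two cycles; let $K_1,K_2$ represent them.

Write $z\mapsto R_z$ for the covering of $SO(3)$ by the unit quaternions. The rotation $g$ has a lift $\cos\frac{2\pi}3+\mathbf n\sin\frac{2\pi}3$, with $\mathbf n$ a unit imaginary quaternion. Use right multiplication by $\mathbf n$ to identify the quaternions with $\mathbb C^2$. Then $R_{\zeta z}=R_zg$.

Apply Lemma 1 with $(r,m,k)=(2,2,4)$ and
$$y_j(z,t)=M\Big(\Big(t_l\int_{R_zK_j}u_l\Big)_{l}\Big).$$
After rotating the cube, we obtain $t\in\Theta$ with $M\big((t_l\int_Ku_l)_l\big)=0$ for all six faces $K$. By (F1), each face carries a function
$$w_K=\sum_l\omega_{K,l}\,t_lu_l,\qquad|\omega_{K,l}|=1,$$
of mean zero. By (1) and Lemma 5,
$$0\ge\sum_lt_l^2\int_{\mathbb S^2}\big(|\nabla u_l|^2-\lambda_Tu_l^2\big)=\sum_K\int_K\big(|\nabla w_K|^2-\lambda_T|w_K|^2\big)\ge0 .$$
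Hence $w_K=a\psi_1+b\psi_2$, with $a,b\in\mathbb C$ depending on $K$.

The values of $w_K$ lie on at most four rays, and $\psi_1/\psi_2$ takes a continuum of values. So $a$ and $b$ are linearly dependent over $\mathbb R$. Multiplying $w_K$ by a phase, we may assume they are real. In a suitable cyclic order, the values of $w_K$ at the vertices of $K$ are $a,b,-a,-b$.

The function $u=\sum t_lu_l$ lies in $H^1(\mathbb S^2)$ and equals $|w_K|$ on $K$. Its traces match across edges, so it is continuous. It takes a constant value $A$ on the vertices of one inscribed tetrahedron, and a constant value $A'$ on those of the other. These are not both zero, since $u\not\equiv0$.

Suppose $AA'\ne0$. Call an edge of $K$ *odd* if $w_K$ has opposite signs at its endpoints, and *even* otherwise. The traces from two adjacent faces are analytic and have equal squares, so they agree up to one overall sign. The type of an edge is therefore independent of the face.

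The pattern $a,b,-a,-b$ shows that consecutive edges of a face have different types. Then the three edges at a vertex of the cube have pairwise different types, which is impossible.

So exactly one of $A,A'$ is zero, and $u$ is a positive multiple of the sum of the four ground states of a tetrahedral partition. By (F2), each triangle carries one label. All four $u_l$ are nonzero, so each label occurs once. ∎

This proves Theorem B for $\mathbb S^2$.

**The Gaussian space $\mathbb R^3$ and the ball.** Replace the faces by the cones over them. Let $\nu(\nu+1)$, with $\nu\ge0$, run over the Neumann eigenvalues of $K$.

- For $\gamma_3$, separation of variables gives the Neumann eigenvalues $\nu+2p$, $p=0,1,\dots$, on each cone. Since $\alpha<2$, the second eigenvalue is $\alpha$.
- For the ball, keep the Dirichlet condition on $|x|=1$. The eigenvalues are $j_{\nu+1/2,p}^2$. Since $j_{\alpha+1/2,1}<j_{5/2,1}<2\pi=j_{1/2,2}$, the second eigenvalue is $j_{\alpha+1/2,1}^2$.

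In both cases the first eigenfunction is positive and radial. The second eigenvalue is the energy of the tetrahedral partition, and its eigenspace is $\operatorname{span}(\psi_1,\psi_2)$ times a positive radial function. The proof of Proposition 6 applies unchanged, with $\int_Ku_l$ replaced by the inner product of $u_l$ with the first eigenfunction. This gives minimality and uniqueness in both settings.

## 5. Higher dimensions

Put
$$q(u)=\int_{\mathbb R^d}\big(|\nabla u|^2-\alpha u^2\big)\,d\gamma_d .$$
For $v\in H^1(\mathbb S^{d-1})$, integration in the radial variable gives
$$q(r^\alpha v)=C_d\int_{\mathbb S^{d-1}}\big(|\nabla v|^2-\alpha(\alpha+d-2)v^2\big),\qquad C_d>0. \tag{9}$$

Extend the ground states of the $T_j$ to $\mathbb R^3$ with homogeneity $\alpha$, and regard them as functions on $\mathbb R^d$. They satisfy $q=0$. With (9), this gives the upper bounds in Theorem B. The lower bounds follow from (9) and the next proposition.

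**Proposition 7.** *For $d\ge3$, there are no segregated $u_1,\dots,u_4\in H^1(\gamma_d)$ with $q(u_l)<0$ for every $l$.*

We use the bisection method of Lovász and Simonovits [LS] and Caffarelli's contraction theorem [Ca]. The theorem says that a probability measure with log-concave density relative to $\gamma_3$ is the image of $\gamma_3$ under a 1-Lipschitz map. Beck and Jerison [BJ] used it in the two-phase problem.

*Proof.* The case $d=3$ was proved in Section 4. Let $d\ge4$ and suppose such functions exist.

We may assume $u_l\in C_c^\infty$. To see this, approximate $(u_l)$ by nonnegative test functions and apply $M$, which is continuous on $H^1$. This gives Lipschitz functions with disjoint bounded positivity sets. Approximate each by a test function in its positivity set.

Put $f_l=\alpha u_l^2-|\nabla u_l|^2$. Choose a closed ball $G_0$ and $\epsilon>0$ such that
$$\int_G(f_l-\epsilon)\,d\gamma_d>0\qquad(l=1,\dots,4) \tag{10}$$
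holds for $G=G_0$.

Enumerate the rational affine subspaces $Z_1,Z_2,\dots$ of codimension four. The half-spaces whose boundaries contain $Z_m$ are parametrized by $\mathbb S^3$. By the Borsuk–Ulam theorem, one such hyperplane bisects the first three integrals (10) over $G_{m-1}$. Let $G_m$ be a closed half on which the fourth integral is positive. Then every $G_m$ satisfies (10).

The convex set $G_\infty=\bigcap G_m$ has dimension at most three. Otherwise some $Z_m$ would meet its relative interior transversally. Every hyperplane containing $Z_m$ would then have points of $G_\infty$ strictly on both sides, contradicting $G_\infty\subset G_m$.

Let $\Pi$ be the orthogonal projection onto a three-dimensional affine space containing $G_\infty$. Identify that space with $\mathbb R^3$, with origin $\Pi(0)$. For large $m$, uniform continuity gives $|f_l\circ\Pi-f_l|\le\epsilon$ on $G_m$.

Let $\mu$ be the normalized image of $\gamma_d|_{G_m}$ under $\Pi$. Then $\int f_l\,d\mu>0$ for every $l$. Marginals of log-concave functions are log-concave (Prékopa), so $\mu$ has log-concave density relative to $\gamma_3$. Take a 1-Lipschitz map $\Phi$ with $\Phi_*\gamma_3=\mu$. The functions $u_l\circ\Phi$ are segregated, and
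$$\int\big(|\nabla(u_l\circ\Phi)|^2-\alpha(u_l\circ\Phi)^2\big)\,d\gamma_3\le-\int f_l\,d\mu<0 .$$
This contradicts the case $d=3$. ∎

### Uniqueness on $\mathbb S^{d-1}$

Let $(D_l)$ be a minimal 4-partition with ground states $v_l$. Put $u_l=r^\alpha v_l$, so that $q(u_l)\le0$ by (9). We show that the $u_l$ depend on only three variables. The use of translations is analogous to the Gaussian multi-bubble argument of Milman and Neeman [MN].

**Claim.** *Let $I\subsetneq\{1,2,3,4\}$, with $q(u_l)=0$ for $l\in I$. There is no segregated family $(\tilde u_l)$ with $\tilde u_l=u_l$ for $l\in I$ and $q(\tilde u_l)<0$ for $l\notin I$.*

*Proof.* For $I=\emptyset$ this is Proposition 7, so assume $I\neq\emptyset$. Let $X\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, and let $Y$ be $X$ times the Gaussian density. Changing variables and using $x\cdot\nabla u_l=\alpha u_l$ gives
$$\frac{d}{d\tau}\Big|_{\tau=0}q\big(u_l\circ(\mathrm{id}+\tau X)\big)=\int\big(2\nabla u_l\cdot DY\,\nabla u_l-|\nabla u_l|^2\operatorname{div}Y\big)\,dx. \tag{11}$$
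The remaining terms combine to $\alpha\operatorname{div}(u_l^2Y)$ and integrate to zero.

It suffices to find $X$ making (11) negative for all $l\in I$. Composing all four $\tilde u_l$ with $\mathrm{id}+\tau X$, for small $\tau>0$, would then contradict Proposition 7.

Suppose there is no such $X$. Separation from the open negative orthant gives $m_l\ge0$, not all zero, such that the $m_l$-weighted sum of (11) vanishes for every $Y$. Thus $w=(\sqrt{m_l}\,u_l)_{l\in I}$ is stationary for the Dirichlet integral under domain variations.

For $l\in I$, the equality $q(u_l)=0$ means that $u_l$ is harmonic in the cone over $D_l$. Testing with $\eta u_l$, $\eta\in C_c^\infty(\mathbb R^d)$, gives $\Delta|w|^2=2|\nabla w|^2$ in $\mathbb R^d$.

These two identities imply Almgren's monotonicity of the frequency $r\int_{B_r}|\nabla w|^2\big/\int_{\partial B_r}|w|^2$ about every centre; see [GS]. Consequently $w$ cannot vanish on a nonempty open set unless $w\equiv0$. But $w\not\equiv0$ vanishes on the cone over $D_j$ for any $j\notin I$. This is a contradiction. ∎

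Applying the claim with $\tilde u_l=u_l$ and $I=\{l:q(u_l)=0\}$ shows that $q(u_l)=0$ for every $l$. Put
$$h_l=|\nabla u_l|^2-\alpha u_l^2,\qquad c_l=\int x\,h_l\,d\gamma_d\in\mathbb R^d .$$
The derivative of $q(u_l(\cdot+se))$ at $s=0$ is $e\cdot c_l$. If the four $c_l$ were linearly independent, a small translation would contradict Proposition 7. So they span a space of dimension at most three.

Let $e$ be a unit vector orthogonal to all $c_l$. Choose coordinates with $e=e_d$, and define the segregated family
$$u_l^s(x)=u_l\big(x_1,\dots,x_{d-1},\ s+\sqrt{1-s^2}\,x_d\big).$$
Let $\varrho_s$ be the density of the normal law $\mathcal N(s,1-s^2)$ relative to $\mathcal N(0,1)$. For $|s|\le\frac12$ it is uniformly bounded, and the $s$-derivatives of $\log\varrho_s$ are quadratic polynomials. Taylor's formula gives
$$\varrho_s(\xi)=1+s\xi+O\big(|s|^3(1+|\xi|)^6\big).$$
By homogeneity, $u_l^2$ and $|\nabla u_l|^2$ have all Gaussian moments. Therefore
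$$q(u_l^s)=\int\big(h_l-s^2|\partial_eu_l|^2\big)\varrho_s(x_d)\,d\gamma_d=-s^2\int|\partial_eu_l|^2\,d\gamma_d+O(|s|^3).$$

Apply the claim with $\tilde u_l=u_l^s$ for small $s\neq0$, and $I=\{l:\partial_eu_l=0\}$. It shows that $\partial_eu_l=0$ for every $l$.

After a rotation, the $u_l$ are thus functions on $\mathbb R^3$. They are $\alpha$-homogeneous and segregated, with $q(u_l)=0$. By (9) for $d=3$ and Proposition 6, they are the tetrahedral ground states. This completes the proof of Theorem B. ∎
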